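# Finite clusters in slightly supercritical percolation above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the tails of finite clusters in high-dimensional percolation at $p=p_c+\varepsilon$, uniformly in small $\varepsilon$ and on all scales. This gives the supercritical exponents $\gamma'=1$, $\Delta'=2$, $\nu'=1/2$, and the surface tension exponent $5/2$. The results hold for the nearest-neighbour model when $d\ge 11$ and for sufficiently spread-out models when $d>6$.

## 1. Results

Fix $d>6$ and $L\ge1$. Consider bond percolation on $\mathbb Z^d$, where $x\sim y$ if $0<\|x-y\|_1\le L$. Write $|x|=\|x\|_\infty$, $\langle x\rangle=1\vee|x|$ and $\Lambda_r=\{x:|x|\le r\}$. Let $\mathcal C$ be the cluster of $0$ and $\operatorname{rad}\mathcal C=\sup_{x\in\mathcal C}|x|$. We make the standard assumption
$$\tau(x):=P_{p_c}(0\leftrightarrow x)\asymp\langle x\rangle^{2-d}.\tag{$*$}$$
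It is known for $L=1$ and $d\ge11$ [Ha, FH], and for every $d>6$ when $L$ is large [HHS].

Throughout, $p=p_c+\varepsilon$, $\xi=\varepsilon^{-1/2}$, and
$$\mathcal I(n)=\min\big\{\varepsilon^2n,\ \varepsilon^{5/2}(n/\varepsilon)^{(d-1)/d}\big\}.$$
The two terms cross at $n=\xi^{d-2}$. Constants $c,C>0$ depend only on $d$ and $L$. We write $X\approx a\,e^{-b}$ for $c\,a\,e^{-Cb}\le X\le C\,a\,e^{-cb}$.

**Theorem.** Assume $(*)$. There is $\varepsilon_0>0$ such that for all $0<\varepsilon\le\varepsilon_0$:

- **(a)** $P_p(n\le|\mathcal C|<\infty)\approx n^{-1/2}e^{-\mathcal I(n)}$ for all $n\ge1$.
- **(b)** $P_p(r\le\operatorname{rad}\mathcal C<\infty)\approx r^{-2}e^{-r/\xi}$ for all $r\ge1$.
- **(c)** $P_p(x\in\mathcal C,\ |\mathcal C|<\infty)\approx\langle x\rangle^{2-d}e^{-|x|/\xi}$ for all $x$.
- **(d)** $-\log P_p(\Lambda_R\not\leftrightarrow\infty)\asymp\varepsilon^{5/2}R^{d-1}$ for all $R\ge\xi$.

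For $n\ge\xi^4$ we have $\mathcal I(n)\ge(\varepsilon^2n)^{(d-1)/d}$. Summing (a) therefore gives
$$E_p\big[|\mathcal C|^k;\,|\mathcal C|<\infty\big]\asymp_k\varepsilon^{1-2k}\qquad(k\ge1),$$
that is, $\gamma'=1$ and $\Delta'=2$. Parts (b) and (c) give $\nu'=1/2$.

### Previous results

Under $(*)$, the critical and slightly subcritical regimes are well understood [AN, BA, KN, HMS, PS], and $P_p(0\leftrightarrow\infty)\asymp\varepsilon$ [BA].

For *fixed* $p>p_c$, the radius of a finite cluster has an exponential tail [CCN, GM] and its volume has tail $\exp(-\Theta(n^{(d-1)/d}))$ [ADS, KZ]. See [DERST, AK] for recent advances. These results do not give the dependence on $\varepsilon$. In general dimension, [DKT] bounds the correlation length by $\exp(C\varepsilon^{-2})$.

Three works are closest to ours.

- Hutchcroft [H1] proved analogues of (a) and (b) on nonamenable graphs satisfying an $L^2$ condition. He noted that the problem was open on $\mathbb Z^d$ even for very large $d$.
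- Gu, Hutchcroft and Li [GHL] found the near-critical order of the diffusivity, the time constant and the slab thresholds for $d\ge9$, assuming two-point asymptotics. They state that the sharp theory of large finite clusters remains open.
- Bai, Gu and Peres [BGP], studying the minimal spanning forest, use capacity to bound the volume and radius of the set invaded before a supercritical cluster is met. That set contains $\mathcal C$ when $\mathcal C$ is finite, which gives upper bounds on the scales $\xi^4$ and $\xi$. The inclusion loses the factor $\varepsilon$ that determines $\gamma'$: the invaded set typically reaches these scales, whereas $\mathcal C$ does so with probability of order $\varepsilon$.

The lower bounds in (b) and (c), and in (a) for $n\le\xi^{d-2}$, follow quickly from known estimates. The main new results are the sharp upper bounds beyond the critical window, and both bounds in the surface regime.

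### Method

Duminil-Copin and Panis [DP] showed that above six dimensions the Simon–Lieb inequality can be reversed. Its boundary term then has mass bounded above and below and acts like the exit distribution of a random walk, so random walk arguments apply to connection probabilities. They worked with boxes and $p\le p_c$. Panis and Schapira [PS] extended the bound on the mass to all sets.

We apply this idea in the *random domain between a finite cluster and the growing infinite cluster*. A last-exit decomposition shows that the two touch at a rate governed by capacity. A finite cluster therefore pays for its capacity (Sections 3–4), and its capacity, measured in boxes of side about $\xi$, is proportional to its volume (Section 5).

## 2. Tools

We always take $\varepsilon$ small. For $D\subset\mathbb Z^d$, let $\mathcal C_D(A)$ be the set of vertices joined to $A$ by open paths in $D$, and let $\mathcal C_D=\mathcal C_D(0)$. Let $\tau_D(x,y)=P_{p_c}(y\in\mathcal C_D(x))$, which is zero unless $x,y\in D$. Put $p_-=p_c-\varepsilon$ and $\tau_-(x)=P_{p_-}(0\leftrightarrow x)$.

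### Quoted estimates

Besides the Harris, BK and tree-graph [AN] inequalities, we use four results valid under $(*)$:
$$1\le p_c\sum_{u\in S,\ v\notin S,\ u\sim v}\tau_S(x,u)\le C\qquad(S\text{ finite},\ x\in S),\tag{1}$$
$$P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2},\tag{2}$$
$$P_{p_c-h}(\operatorname{rad}\mathcal C\ge r)\approx r^{-2}e^{-r\sqrt h}\qquad(0\le h\le p_c/2),\tag{3}$$
$$\tau_-(x)\approx\langle x\rangle^{2-d}e^{-|x|/\xi}.\tag{4}$$
In (1), the lower bound is from [DT] and the upper bound is [PS, Theorem 1.4]. Estimate (2) is from [BA], and (3) from [KN, HMS]. In (4), the upper bound is from [HMS] and the lower bound from [PS].

### Subcritical moments

By (4), $\chi:=\sum_x\tau_-(x)\le C\xi^2$. Among $j+1$ displacements summing to $x$, one has norm at least $|x|/(j+1)$. Hence
$$\tau_-^{*(j+1)}(x)\le C(j+1)^{d-1}\chi^j\langle x\rangle^{2-d}.\tag{5}$$
The tree-graph inequality gives $E_{p_-}|\mathcal C|^k\le2^kk!\chi^{2k-1}$. Applying (5) to the branch from $0$ to $x$ in each tree, it also gives $E_{p_-}[|\mathcal C|^k;x\in\mathcal C]\le C^{k+1}k!\chi^{2k}\langle x\rangle^{2-d}$. So for some constant $s_0>0$,
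$$E_{p_-}\big[|\mathcal C|^2e^{s_0\varepsilon^2|\mathcal C|}\big]\le C\xi^6,\qquad E_{p_-}\big[e^{s_0\varepsilon^2|\mathcal C|};x\in\mathcal C\big]\le C\langle x\rangle^{2-d}.\tag{6}$$

### Changing the parameter

For $q\le p_c+3\varepsilon$ we have the known bounds
$$P_q(|\mathcal C|\ge n)\le C(n^{-1/2}+\varepsilon),\qquad P_q(\operatorname{rad}\mathcal C\ge r)\le C(r^{-2}+\varepsilon).\tag{7}$$
Here is a proof by the entropy method of [DM]. Take $q=p_c+3\varepsilon$ and explore $\mathcal C$ until it is exhausted or $n$ vertices are found. The relative entropy of the exploration at $p_c$ with respect to that at $q$ is at most $C\varepsilon^2E_{p_c}[|\mathcal C|\wedge n]\le C\varepsilon^2\sqrt n$. It dominates the squared Hellinger distance. Hence $P_q(E)\le2P_{p_c}(E)+C\varepsilon^2\sqrt n$ for $E=\{|\mathcal C|\ge n\}\cup\{\operatorname{rad}\mathcal C\ge n^{1/4}\}$. This proves (7) for $n\le\xi^4$ and $r\le\xi$, and monotonicity gives the rest.

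Next let $\mathcal F$ be a family of sets of size at most $n$. For $q\pm h$ near $p_c$,
$$P_q(\mathcal C_D\in\mathcal F)^2\le e^{Ch^2n}\,P_{q-h}(\mathcal C_D\in\mathcal F)\,P_{q+h}(\mathcal C_D\in\mathcal F).\tag{8}$$
Indeed, each possible cluster, viewed as a subgraph, has probability $w(q)=q^a(1-q)^b$ with $a+b\le Cn$. Thus $w(q)^2\le e^{Ch^2n}w(q-h)w(q+h)$, and Cauchy–Schwarz applies.

### Distinct clusters

Let $q\le p_c$, let $U$ be finite, and let $f\ge0$ be nondecreasing. With the product taken over the clusters $Z$ in any domain,
$$E_q\prod_Z\big(1+|Z\cap U|f(|Z|)\big)\le\exp\big(|U|\,E_qf(|\mathcal C|)\big).\tag{9}$$
To see this, expand the product as $\sum_k\frac1{k!}\sum\prod_{i\le k}f(|Z(x_i)|)$, where the inner sum is over $x_1,\dots,x_k\in U$ in distinct clusters $Z(x_i)$. Reveal these clusters in turn. Each is stochastically dominated by a fresh cluster in $\mathbb Z^d$.

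### Capacity

Let $G\asymp\tau$ be the Green function of simple random walk. For a measure $\nu$, write $|\nu|$ for its mass and $G\nu$, $\tau\nu$ for the convolutions. The capacity of a finite set $A$ is
$$\operatorname{cap}A=\max\{|\nu|:G\nu\le1\}=\max\{2|\nu|-\nu\cdot G\nu\},$$
where $\nu$ ranges over measures on $A$. Both maxima are attained by the equilibrium measure, for which $G\nu=1$ on $A$. Infinite sets have infinite capacity.

Capacity is monotone, subadditive and at most the cardinality. A cube of side $\ell$ has capacity of order $\ell^{d-2}$. We also use $\sum_{x\in Y}G(x-y)\le C|Y|^{2/d}$, and $(G*\tau*\tau)(0)<\infty$, which holds because $d>6$.

Put $\mathcal E(Y)=\sum_{x,y\in Y}G(x-y)$. Let $\nu$ be the equilibrium measure of $B$, and suppose $G\nu\le1/2$ on $Y$. The test measure $\nu+\lambda1_Y$ gives, for $\lambda\ge0$,
$$\operatorname{cap}(B\cup Y)\ge\operatorname{cap}B+\lambda|Y|-\lambda^2\mathcal E(Y).\tag{10}$$

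## 3. Growing a cluster past an obstacle

### The growth process

Take a finite set $V$, disjoint sets $A,B_0\subset V$, and a *window* $\Lambda\subset V$. We call $A$ the *obstacle*. Let $\omega$ be critical percolation in $V\setminus(A\cup B_0)$. Give each edge inside $\Lambda\setminus A$ an independent rate-one exponential clock. Let $B_t$ be the set of vertices joined to $B_0$ by edges that are $\omega$-open or have rung by time $t$. Given $(B_s)_{s\le t}$, the restriction of $\omega$ to $V\setminus(A\cup B_t)$ is still critical percolation.

Write $S=\Lambda\setminus B_t$. Let $\sum_{(u,v)}$ denote the sum over $u\in S$ and $v\in B_t\cap\Lambda$ with $u\sim v$. Define
$$H_t(x)=\sum_{(u,v)}\tau_S(x,u),\qquad H_t^A(x)=\sum_{(u,v)}\tau_{S\setminus A}(x,u),$$
$$m_t(a)=\sum_{y\in\Lambda,\ y\sim a}\big(1_{y\in B_t}+H_t^A(y)\big)\qquad(a\in A\cap\Lambda).$$
By (1), $H_t^A\le H_t\le C$.

Split an open self-avoiding path from $x$ to $u$ at its last visit to $A$, if there is one. The BK inequality gives
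$$\tau_S(x,u)\le\tau_{S\setminus A}(x,u)+\sum_{a\in A\cap\Lambda}\tau(x-a)\Big(1_{a=u}+\sum_{y\sim a}\tau_{S\setminus A}(y,u)\Big).$$
Summing over $(u,v)$ yields the last-exit inequality
$$H_t\le H_t^A+\tau m_t.\tag{11}$$

Let $Z_u$ be the $\omega$-cluster of $u$ in $S\setminus A$, with $Z_u=\emptyset$ for $u\in A$. For every increasing set function $F$, Russo's formula gives
$$\frac d{dt}EF(B_t)\ge E\sum_{(u,v)}\big[F(B_t\cup Z_u)-F(B_t)\big].\tag{12}$$
Let $e_\Lambda(A,B)$ count the edges inside $\Lambda$ between $A$ and $B$. For $F=e_\Lambda(A,\cdot)$, the right side of (12) equals $E[|m_t|-e_\Lambda(A,B_t)]$. Integrating up to a time $\delta\le1$ gives
$$E\,\Pi\le2E\,e_\Lambda(A,B_\delta),\qquad\text{where }\Pi:=\int_0^\delta|m_t|\,dt.\tag{13}$$

For an integer $\ell\ge L$, tile $\mathbb Z^d$ by the cubes $Q_z=\ell z+\{0,\dots,\ell-1\}^d$. We call the indices $z$ *sites* and give them nearest-neighbour adjacency. A set $B$ is *fat at $z$* if $\operatorname{cap}(B\cap Q_z)\ge\kappa\ell^{d-2}$.

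**Lemma 1.** There is an integer $M\ge3$ such that, for every small enough $\kappa>0$, there are $c_1,C_1>0$ with the following property. If $\Lambda=\Lambda_{M\ell}$ and $B_0$ is fat at $0$ or at a site adjacent to $0$, then:

1. $\Pi\ge c_1\delta\operatorname{cap}(A\cap Q_0)$.
2. $P\big(B_\delta\text{ is not fat at }0\text{ and }\Pi<c_1\delta\ell^{d-2}\big)\le C_1/(\delta\ell^2)$.

*Proof.* Let $\mu$ be the equilibrium measure of $B_0\cap\Lambda_{2\ell}$, so that $|\mu|\ge\kappa\ell^{d-2}$. For $x\in Q_0\setminus B_t$ and $b\notin S$, the Simon–Lieb inequality (BK at the first exit from $S$) reads
$$\tau(x-b)\le p_c\sum_{u\in S,\ v\notin S,\ u\sim v}\tau_S(x,u)\,\tau(v-b).$$
Integrate against $\mu$ and separate $v\in B_t\cap\Lambda$ from $v\notin\Lambda$. The upper bound in (1) gives
$$c|\mu|\ell^{2-d}\le CH_t(x)+C|\mu|\big((M-2)\ell\big)^{2-d}.$$
Fixing $M$ large, we obtain $H_t\ge c\kappa$ on $Q_0\setminus B_t$.

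Since $H_t^A=0$ on $A$, (11) gives $\tau m_t\ge c\kappa$ on $A\cap Q_0$. Integrating against the equilibrium measure of $A\cap Q_0$ gives $|m_t|\ge c\kappa\operatorname{cap}(A\cap Q_0)$. This proves part 1 for small $c_1$.

Call $t$ *productive* if $B_t$ is not fat at $0$ and $|m_t|<2c_1\ell^{d-2}$. At such a time, let $\nu$ be the equilibrium measure of $B_t\cap Q_0$, and set $Y=\{x\in Q_0:G\nu(x)\le1/2\}$. This set is disjoint from $B_t$. Since $\sum_{x\in Q_0}G\nu(x)\le C\kappa\ell^d$, we have $|Y|\ge\ell^d/2$ for small $\kappa$. By (11), for $c_1$ small,
$$\sum_{(u,v)}E\big[|Z_u\cap Y|\,\big|\,B_t\big]=\sum_{x\in Y}H_t^A(x)\ge c\kappa|Y|-C\ell^2|m_t|\ge c\kappa\ell^d.$$
By the tree-graph inequality and $H_t^A\le C$,
$$\sum_{(u,v)}E\big[\mathcal E(Z_u\cap Y)\,\big|\,B_t\big]\le\sum_{x,y\in Y}\sum_wH_t^A(w)\tau(w-x)\tau(w-y)G(x-y)\le C\ell^d.$$
Apply (10), with $\lambda$ a small multiple of $\kappa$, and then (12). With $c'=c'(\kappa)>0$,
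$$\frac d{dt}E\operatorname{cap}(B_t\cap Q_0)\ge c'\ell^d\,P(t\text{ is productive}).$$
The capacity never exceeds $C\ell^{d-2}$, so the expected productive time is at most $C/(c'\ell^2)$. On the event in part 2, at least half of $[0,\delta]$ is productive. Markov's inequality concludes. ∎

### Touching edges are costly

The next lemma is a form of the sprinkling argument in [H2, DERST].

**Lemma 2.** Let $\omega$ be an independent percolation in a finite set $V$, with arbitrary edge probabilities. Let $\zeta$ be a further independent percolation of parameter $1-e^{-\delta}$, and let $\mathcal C_D(\cdot)$ refer to $\omega\cup\zeta$. Fix disjoint $A_0,B_0\subset V$. For $A_0\subset A\subset V\setminus B_0$, let $\mathcal K^A$ be the $\omega$-cluster of $B_0$ in $V\setminus A$, and put $\psi(A)=E\,e_V(A,\mathcal K^A)$. For any family $\mathcal F$ of such sets,
$$\sum_{A\in\mathcal F}P\big(\mathcal C_V(A_0)=A\big)e^{\delta\psi(A)}\le\max_{A_0\subset D\subset V}P\big(\mathcal C_D(A_0)\in\mathcal F\big).$$

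*Proof.* Let $E_A$ be the event that $\mathcal C_A(A_0)=A$, all edges leaving $A$ are $\omega$-closed, and those among them not ending in $\mathcal K^A$ are also $\zeta$-closed. The set $\mathcal K^A$ is independent of the edges touching $A$. So, by Jensen's inequality,
$$P(E_A)=P(\mathcal C_V(A_0)=A)\,E\,e^{\delta e_V(A,\mathcal K^A)}\ge P(\mathcal C_V(A_0)=A)\,e^{\delta\psi(A)}.$$
Let $\mathcal K$ be the $\omega$-cluster of $B_0$ in $V$. On $E_A$ we have $\mathcal K=\mathcal K^A$ and $\mathcal C_{V\setminus\mathcal K}(A_0)=A$. In particular, the events $E_A$ are disjoint. Given $\mathcal K$, the edges inside $V\setminus\mathcal K$ have their original law, and the claim follows. ∎

### A fat cluster exists

The next proof uses the bipartition argument of [AKS].

**Lemma 3.** Let $\omega$ be critical percolation in $\Lambda=\Lambda_{M\ell}$. Let $\zeta_1,\zeta_2$ be independent percolations there of parameter $1-e^{-\delta}$, with $\delta\le1$. If $\kappa$ is small enough, and then $\delta\ell^2$ is large enough, then with probability at least $c$ some cluster of $\omega\cup\zeta_1\cup\zeta_2$ is fat at $0$.

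*Proof.* Call an $\omega$-cluster *large* if it has at least $s=\lceil c_2\ell^4\rceil$ vertices. Let $\mathcal L$ be the set of vertices of $Q_0$ in large clusters. By (2) and (3), we can fix $c_2$ so small that, for large $\ell$ and $x\in Q_0$,
$$P(x\in\mathcal L)\ge P_{p_c}(|\mathcal C|\ge s)-P_{p_c}(\operatorname{rad}\mathcal C\ge\ell)\ge\ell^{-2}.$$
Moreover,
$$P(x,y\in\mathcal L)\le Cs^{-1}+Cs^{-1/2}(\tau*\tau)(x-y).$$
The first term covers distinct clusters, by BK. For the second, mark vertices independently with probability $1/s$. A large cluster contains a mark with probability at least $1/2$, and a given vertex is joined to a mark with probability at most $Cs^{-1/2}$. Now apply BK to a tree joining $x$, $y$ and a mark.

Thus $E|\mathcal L|\ge\ell^{d-2}$ and $E\,\mathcal E(\mathcal L)\le C\ell^{d-2}$. By (10) with $B=\emptyset$, $E\operatorname{cap}\mathcal L\ge c\ell^{d-2}$. Since $\operatorname{cap}\mathcal L\le C\ell^{d-2}$, for small $\kappa$ we get $P(\operatorname{cap}\mathcal L\ge3\kappa\ell^{d-2})\ge c$.

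Suppose that this event holds and that no cluster of $\omega\cup\zeta_1\cup\zeta_2$ is fat at $0$. Add the traces of these clusters on $\mathcal L$ one at a time until their union is fat. By subadditivity, the rest of $\mathcal L$ is also fat. So there are disjoint fat sets $A_0,B_0$, each a union of large $\omega$-clusters, that are not connected in $\omega\cup\zeta_1\cup\zeta_2$.

Fix disjoint fat sets $A_0,B_0$. Condition on a state of the $\omega$-edges touching them that makes each a union of large clusters. Apply Lemma 2 in $V=\Lambda$ to the pair $(\omega\cup\zeta_1,\zeta_2)$. For each $A\supset A_0$ disjoint from $B_0$, the set $\mathcal K^A$ has the law of $B_\delta$ in the growth process. So (13) and Lemma 1 give $\psi(A)\ge c'\delta\ell^{d-2}$, with $c'=c'(\kappa)>0$. The conditional probability that $A_0\not\leftrightarrow B_0$ is therefore at most $\exp(-c'\delta^2\ell^{d-2})$.

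If there are $N$ large clusters, there are at most $3^N$ pairs $(A_0,B_0)$. By (9) with $f(k)=(2/s)1_{k\ge s}$, we have $E\,3^N\le\exp(C\ell^{d-6})$. Hence a disconnected fat pair exists with probability at most $\exp\big(\ell^{d-6}[C-c'(\delta\ell^2)^2]\big)$. This is as small as we wish when $\delta\ell^2$ is large. ∎

## 4. A finite cluster pays for its capacity

Fix $M$ and $\kappa$ as above, with $\kappa$ also small enough that $Q_z$ is fat at $z$. Put $M'=(2M+1)^d$ and $\delta=\varepsilon/(4M')$.

Let $\varrho>0$ be a small constant, chosen by the two Peierls arguments below. Set $\ell=\lceil K_0\xi\rceil$, with the constant $K_0\ge1$ so large that Lemma 3 applies and $C_1/(\delta\ell^2)\le\varrho$. Define
$$\Gamma(A)=\sum_z\operatorname{cap}(A\cap Q_z)\ \ge\ \operatorname{cap}A.$$

### The block exploration

This is a dynamic renormalisation in the spirit of [GM]. Let $\mathbb B$ be the set of sites $z$ with $|z|\le N$, and let $V=\Lambda_{(N+M)\ell}$. We start with an obstacle $A$, a set $B_0$, and some sites declared *reached*.

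While there is an unexamined, unreached site $z\in\mathbb B$ adjacent to a reached site, examine the first one. To do so, run the growth process from the current set for time $\delta$ in the window $\ell z+\Lambda_{M\ell}$. All steps use the same $\omega$, and each site has its own clocks. Let $\Pi_z$ be the value of $\Pi$ for this step. Declare $z$:

- *reached* if the new set is fat at $z$;
- *blocked* if it is not reached and $\Pi_z\ge c_1\delta\ell^{d-2}$;
- *failed* otherwise.

At each step, $\omega$ is unexamined outside the current set. In both applications below, the current set is fat at a neighbour of $z$. By Lemma 1, each step fails with conditional probability at most $\varrho$. On an enlarged probability space, the failed sites therefore lie in an i.i.d. set of *marked* sites of density $\varrho$.

Each edge lies in at most $M'$ windows. So $\omega$ together with all clocks that ring by time $\delta$ is dominated by percolation at $p_c+\varepsilon/4$.

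**Proposition 4.** For every finite $A_0$ and every family $\mathcal F$ of finite sets containing $A_0$,
$$\sum_{A\in\mathcal F}P_p\big(\mathcal C_{\mathbb Z^d}(A_0)=A\big)\exp\big[c\varepsilon^2\operatorname{cap}A+c\,\mathcal I(\Gamma(A))\big]\le\sup_{D\supset A_0}P_p\big(\mathcal C_D(A_0)\in\mathcal F\big).$$

*Proof.* We may assume that $\mathcal F$ is finite. Choose $N$ so that all its members lie in $V_0=\bigcup_{z\in\mathbb B}Q_z$, and put $B_0=V\setminus V_0$. All neighbours of $V_0$ lie in $V$.

Apply Lemma 2 with $\omega$ of parameter $p_c+\varepsilon/2$, sprinkled up to $p$. It remains to prove that, for $A\subset V_0$,
$$\varepsilon\psi(A)\ge c\varepsilon^2\operatorname{cap}A\qquad\text{and}\qquad\varepsilon\psi(A)\ge c\,\mathcal I(\Gamma(A)).\tag{14}$$

For the first bound, run a single growth process with window $V$ for time $\delta$. The lower bound in (1) gives $H_t\ge1$ on $A$. By (11), $\tau m_t\ge1$ on $A$, so $|m_t|\ge c\operatorname{cap}A$. Now use (13).

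For the second bound, run the block exploration with all sites outside $\mathbb B$ initially reached. Summing (13) over the steps gives
$$E\sum_{z\text{ examined}}\Pi_z\le2M'\psi(A).\tag{15}$$

Let $\mathcal H$ be a component of the final set of unreached sites. It is finite and connected, and its complement is connected. Its inner vertex boundary $\partial\mathcal H$ is therefore connected for $\ell^\infty$-adjacency [DePi]. Every site of $\partial\mathcal H$ is blocked or failed.

Call $z$ *nice* if, for every finite connected $\mathcal H\ni z$ with connected complement, at most half of $\partial\mathcal H$ is marked. There are at most $C^k$ such boundaries of size $k$. So $z$ fails to be nice with probability at most $\sum_{k\ge1}(2C\sqrt\varrho)^k$, which is at most $1/2$ for small $\varrho$.

Put $w_z=\ell^{2-d}\operatorname{cap}(A\cap Q_z)\le C$ and $\Phi(w)=\min\{w,w^{(d-1)/d}\}$. The function $\Phi$ is increasing, concave and subadditive. By isoperimetry, each component $\mathcal H$ containing a nice site contains at least $c|\mathcal H|^{(d-1)/d}\ge c\,\Phi(\sum_{z\in\mathcal H}w_z)$ blocked sites. Using part 1 of Lemma 1 at the reached sites, we get
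$$\sum_{z\text{ examined}}\Pi_z\ge c\varepsilon\ell^{d-2}\Big(\sum_{z\text{ reached}}w_z+\#\{\text{blocked sites}\}\Big)\ge c\varepsilon\ell^{d-2}\,\Phi\Big(\sum_{z\text{ nice}}w_z\Big).$$
Since $\Phi(\theta w)\ge\theta\Phi(w)$ for $0\le\theta\le1$, the last factor has expectation at least $\frac12\Phi(\sum_zw_z)$. Finally, $\mathcal I(n)=\varepsilon^2\xi^{d-2}\Phi(n/\xi^{d-2})$ and $\ell\asymp\xi$. So (15) gives the second bound in (14). ∎

**Proposition 5.** For each $n\ge\xi^{d-2}$ there are $R\in[\xi,C(n/\varepsilon)^{1/d}]$ and $x\in\Lambda_R$ such that $P_p(|\mathcal C_{\Lambda_R}(x)|\ge n)\ge c\xi^{-d}$.

*Proof.* Let $\omega$ be critical percolation in $V$, and add $\zeta_1\cup\zeta_2$ in $\Lambda_{M\ell}$. By Lemma 3, there is a deterministic $x\in Q_0$ whose cluster $B_0$ is fat at $0$ with probability at least $c\ell^{-d}$. Given $B_0$, the configuration $\omega$ in $V\setminus B_0$ is critical percolation.

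On this event, run the block exploration with $A=\emptyset$ and only $0$ initially reached. No site is blocked, since $\Pi_z=0$. So every site joined to $0$ by an unmarked path in $\mathbb B$ is reached. For small $\varrho$, the standard Peierls argument shows that each site of $\mathbb B$ has this property with probability at least $1/2$, uniformly in $N$.

Hence at least a quarter of $\mathbb B$ is reached with probability at least $1/3$. Each reached cube contains at least $\kappa\ell^{d-2}$ vertices joined to $x$ in $V$. The total sprinkling is at most $2\delta+\varepsilon/4\le\varepsilon$. Take $N=\lceil C(n/\xi^{d-2})^{1/d}\rceil$ and $R=(N+M)\ell$. ∎

## 5. Capacity is proportional to volume

**Proposition 6.** There is $c_0>0$ such that, for all $q\in[p_c,p]$, $D\ni0$ and $n\ge1$,
$$P_q\big(|\mathcal C_D|\ge n,\ \Gamma(\mathcal C_D)\le c_0n\big)\le Ce^{-c\varepsilon^2n}.$$

*Proof.* Write the configuration in $D$ as $\omega\cup\zeta$, where $\omega$ has parameter $p_-$ and $\zeta$ is independent with parameter at most $C\varepsilon$.

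**The exploration.** Start with $B=\emptyset$. The first step adds the $\omega$-cluster $Z$ of $0$ to $B$. Each later step tests in $\zeta$ one untested edge from $B$ to $D\setminus B$. If the edge is open, we add the $\omega$-cluster $Z$ of its outer endpoint; otherwise we put $Z=\emptyset$. We stop when $|B|\ge n$ or no such edge remains.

There are at most $Cn$ steps, and we end with $|B|\ge n$ if $|\mathcal C_D|\ge n$. Given the past, a cluster added at a vertex $y$ is dominated by a $p_-$-cluster of $y$ in $\mathbb Z^d$.

Let $\alpha\in(0,1)$ be a small constant. Before a step, call $Q_z$ *saturated* if $\operatorname{cap}(B\cap Q_z)>\alpha\xi^{d-2}$. Let $U$ be the union of the saturated cubes. Let $\nu_z$ be the equilibrium measure of $B\cap Q_z$, and set
$$W=\bigcup_{Q_z\text{ unsaturated}}\{x\in Q_z:G\nu_z(x)>1/2\}.$$
By Markov's inequality, $|W\cap Q_z|\le C\alpha\xi^d$ for every $z$. Define the *loss* of the step by
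$$X=\min\big\{|Z|,\ |Z\cap W|+\alpha\mathcal E(Z)+(|Z|\wedge\alpha\xi^4)\big\}.$$
Applying (10) in each cube with $\lambda=\alpha$ gives
$$\Gamma(B\cup Z)-\Gamma(B)\ge\alpha|Z\setminus(U\cup W)|-\alpha^2\mathcal E(Z).$$
Since $X<|Z|$ forces $|Z|>\alpha\xi^4$, it follows that
$$|Z|\le X+\alpha^{-1}\big[\Gamma(B\cup Z)-\Gamma(B)\big]+|Z\cap U|\,1_{|Z|>\alpha\xi^4}.\tag{16}$$

**The total loss.** The loss is increasing in $Z$, so we may estimate it for a $p_-$-cluster $Z$ of $y$ in $\mathbb Z^d$. By (4),
$$E|Z\cap W|\le C\sum_ze^{-c\operatorname{dist}(y,Q_z)/\xi}\,|W\cap Q_z|^{2/d}\le C\alpha^{2/d}\xi^2.$$
The tree-graph inequality gives $E\,\mathcal E(Z)\le\chi\cdot(G*\tau*\tau)(0)\le C\xi^2$. By (2), $E[|Z|\wedge\alpha\xi^4]\le C\sqrt\alpha\,\xi^2$. Using $X\le|Z|$ and (6), we get for $s\le s_0$
$$E\,e^{s\varepsilon^2X}-1\le s\varepsilon^2EX+Cs^2\varepsilon^4\xi^6\le C\varepsilon s(\alpha^{2/d}+s).$$

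Every step after the first adds a cluster with conditional probability at most $C\varepsilon$. Multiplying the conditional bounds over all steps gives
$$E\,e^{s\varepsilon^2\sum X}\le C\exp\big(Cs(\alpha^{2/d}+s)\varepsilon^2n\big).$$
Fixing $\alpha$ and $s$ small, we obtain $P(\sum X\ge n/2)\le Ce^{-c\varepsilon^2n}$.

**Saturated cubes.** For a finite set $T$, let $\mathcal N(T)$ count its vertices that lie in $\omega$-clusters of size greater than $\alpha\xi^4$. Take $c_0\le\alpha/4$. Suppose that $|\mathcal C_D|\ge n$, $\Gamma(\mathcal C_D)\le c_0n$ and $\sum X<n/2$. Summing (16) gives $\mathcal N(U_*)\ge n/4$, where $U_*$ is the set $U$ just before the last step.

The set $U_*$ consists of at most $k=\lfloor c_0n/(\alpha\xi^{d-2})\rfloor$ cubes, so we may assume $k\ge1$. These cubes all meet a connected set that contains $0$ and has fewer than $n$ vertices. Traversing a spanning tree of that set, we can specify them by points $x_1,\dots,x_k$, repetitions allowed, with $x_0=0$ and $\sum_i|x_i-x_{i-1}|\le2Ln$. The number of choices is at most
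$$e^{2Lk}\Big(\sum_ye^{-k|y|/n}\Big)^k\le(Cn/k)^{dk}.$$
For fixed $c_0$, this is $\exp(O(n\xi^{2-d}\log\xi))$. Because $d>6$, it equals $e^{o(1)\varepsilon^2n}$ as $\varepsilon\to0$, uniformly in $n$.

Fix one choice $T$, so that $|T|\le k\ell^d\le Cc_0\alpha^{-1}n\xi^2$. Apply (9) with $f(j)=s\varepsilon^2e^{s\varepsilon^2j}1_{j>\alpha\xi^4}$, and then (6):
$$E\,e^{s\varepsilon^2\mathcal N(T)}\le\exp\big(Cs\varepsilon^2|T|\alpha^{-2}\xi^{-2}\big)\le\exp\big(Cc_0\alpha^{-3}s\varepsilon^2n\big).$$
For $c_0$ small, this gives $P(\mathcal N(T)\ge n/4)\le e^{-s\varepsilon^2n/8}$. A union bound over $T$ finishes the proof. ∎

**Corollary 7.** There is $c_3>0$ such that, for $\xi^4\le n\le\xi^5$ and $D\ni0$,
$$P_p\big(|\mathcal C_D|\ge n,\ \operatorname{cap}\mathcal C_D\le c_3n\big)\le Ce^{-cn^{1/5}}\le C\xi^{2-d}e^{-c\varepsilon^2n}.$$

*Proof.* We first show that $\operatorname{cap}A\ge c\min\{\Gamma(A),\xi^{d-2}\}$ for finite $A$. Sum the equilibrium measures of the sets $A\cap Q_z$, and scale the sum down to mass $\min\{\Gamma(A),\xi^{d-2}\}$. Its potential is at most $3^d+C\ell^{2-d}\xi^{d-2}\le C$, as required.

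Now use this inequality and Proposition 6 with $\varepsilon$ replaced by $\varepsilon_1=n^{-2/5}\ge\varepsilon$, and with $q=p$. Here $\xi_1^{d-2}\ge\xi_1^5=n$ and $\varepsilon_1^2n=n^{1/5}$, which gives the first bound. The second holds because $n^{1/5}\ge\max\{\xi^{4/5},\varepsilon^2n\}$. ∎

## 6. Proofs of (d) and (a)

### Part (d)

Apply Proposition 4 with $A_0=\Lambda_R$ and all finite $A\supset A_0$. These sets satisfy $\Gamma(A)\ge\Gamma(\Lambda_R)\ge c\varepsilon R^d$. Hence $P_p(\Lambda_R\not\leftrightarrow\infty)\le\exp(-c\varepsilon^{5/2}R^{d-1})$.

For the converse, we lower the edge probabilities in nested shells. Put $q_0=p$. Put $q_k=p_c-4^k\varepsilon$ for $1\le k\le k_*$, where $k_*$ is the last index for which this is at least $p_c/2$, and put $q_{k_*+1}=0$. Let $r_k=\lceil2^{-k/2}\xi\rceil$. By (3) and (7), for $0\le k\le k_*$,
$$q_k-q_{k+1}\le C4^k\varepsilon,\qquad\pi_k:=P_{q_k}(\operatorname{rad}\mathcal C\ge r_k)\le C2^k\varepsilon\,e^{-c2^{k/2}}.$$

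Define $w_{k_*+1}=L$ and $w_k=w_{k+1}+r_k+L$, so that $w_0\le C\xi$. Set $R'=R+w_0+1$ and
$$U_k=\{x:\big||x|-R'\big|\le w_k\},\qquad O=\{x:|x|>R'+w_0\},\qquad\mathcal D=\{\Lambda_R\not\leftrightarrow O\}.$$
In stage $k=0,\dots,k_*$, lower the parameter $q$ of the edges inside $U_{k+1}$ continuously from $q_k$ to $q_{k+1}$. After the last stage, $\mathcal D$ has probability one.

During stage $k$, Russo's formula gives
$$-\frac d{dq}P(\mathcal D)=\frac1{1-q}\sum_{u,v\in U_{k+1},\ u\sim v}P(u\leftrightarrow\Lambda_R,\ v\leftrightarrow O,\ \mathcal D).$$
Condition on the cluster of $\Lambda_R$, and then use Harris's inequality. Each summand is at most
$$P(v\leftrightarrow O)\,P(u\leftrightarrow\Lambda_R,\mathcal D)\le P(v\leftrightarrow O)\,P(u\leftrightarrow\Lambda_R)\,P(\mathcal D)\le\pi_k^2P(\mathcal D).$$
The last step holds because the boxes of radius $r_k+L$ around $u$ and $v$ lie in $U_k$, where all parameters are at most $q_k$. Integrating over all stages,
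$$-\log P_p(\mathcal D)\le C|U_0|\sum_k4^k\varepsilon\,\pi_k^2\le C\xi R^{d-1}\varepsilon^3=C\varepsilon^{5/2}R^{d-1}.$$
Since $\mathcal D$ implies $\Lambda_R\not\leftrightarrow\infty$, this proves (d). ∎

### Part (a)

**Upper bound.** For $n\le\xi^4$, use (7). For $n\ge\xi^4$ and a small constant $c_4$,
$$P_p\big(|\mathcal C|\ge n,\ \Gamma(\mathcal C)\le c_4n\big)\le C\varepsilon e^{-c\varepsilon^2n}.$$
This follows from Corollary 7 when $n\le\xi^5$. When $n>\xi^5$ it follows from Proposition 6, since then $\varepsilon^2n\ge\xi$. By Proposition 4 and (7),
$$P_p\big(n\le|\mathcal C|<\infty,\ \Gamma(\mathcal C)>c_4n\big)\le e^{-c\mathcal I(n)}P_p(|\mathcal C|\ge n)\le C\varepsilon e^{-c\mathcal I(n)}.$$
Finally, $\varepsilon=n^{-1/2}(\varepsilon^2n)^{1/2}\le n^{-1/2}\mathcal I(n)$, and the factor $\mathcal I(n)$ is absorbed by the exponential.

**Lower bound.** By (2), $P_{p_c}(n\le|\mathcal C|\le Kn)\ge cn^{-1/2}$ for a large constant $K$. Under $P_{p_-}$, this event has probability at most $Cn^{-1/2}$. So (8), with $q=p_c$ and $h=\varepsilon$, gives
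$$P_p(n\le|\mathcal C|<\infty)\ge cn^{-1/2}e^{-C\varepsilon^2n}.$$
This settles the case $n\le\xi^{d-2}$.

For larger $n$, take $R$ and $x$ from Proposition 5. The event $\{\Lambda_R\not\leftrightarrow\infty\}$ is independent of the edges inside $\Lambda_R$. By (d) and translation invariance,
$$P_p(n\le|\mathcal C|<\infty)\ge c\xi^{-d}\exp(-C\varepsilon^{5/2}R^{d-1})\ge e^{-C\mathcal I(n)},$$
where we used $\mathcal I(n)\ge\xi^{d-6}\ge\xi$. ∎

## 7. Proof of (b)

**Lower bound.** Put $n=K\min\{r^4,\xi^3r\}$. For $K$ large, $P_{p_-}(|\mathcal C|>n)$ is at most half the lower bound in (3) with $h=\varepsilon$. This follows from (2) if $r\le\xi$, and from (6) otherwise. Thus
$$P_{p_-}(\operatorname{rad}\mathcal C\ge r,\ |\mathcal C|\le n)\ge cr^{-2}e^{-Cr/\xi}.$$
At $p_c-3\varepsilon$, the same event has probability at most $Cr^{-2}$. Apply (8) with $q=p_-$ and $h=2\varepsilon$, noting that $\varepsilon^2n\le Kr/\xi$.

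**Upper bound for $r=O(\xi^2)$.** For $r\le\xi$, use (7). For $r\ge\xi$, apply (8) with $q=p$ and $h=2\varepsilon$, followed by (3) and (7). For a small constant $b\in(0,1)$ and every $D\ni0$, this gives
$$P_p\big(\operatorname{rad}\mathcal C_D\ge r,\ |\mathcal C_D|\le b\xi^3r\big)\le C\varepsilon e^{-cr/\xi}.\tag{17}$$
If $r=O(\xi^2)$, then $\xi^3r=O(\xi^{d-2})$, so (a) gives the same bound for $P_p(b\xi^3r\le|\mathcal C|<\infty)$. Since $\varepsilon=r^{-2}(r/\xi)^2$, the claim follows in this range.

**Upper bound for larger $r$.** Let $R=\lceil\xi^2\rceil$ and $\gamma=c_3b\xi^5$. Call a vertex $y$ *thin* if its cluster in $y+\Lambda_{2R}$ reaches distance $R$ from $y$ and has capacity less than $\gamma$. By (17) and Corollary 7, this has probability at most $Ce^{-c\xi}$.

We coarse-grain paths as in [GRS]. Put $R_0=R$ and $R_{j+1}=2(R_j+L)+10R(3/2)^j$, so that $R_j\le CR2^j$. Define *patterns* recursively:

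- The $0$-pattern rooted at $x$ is $\{x\}$.
- A $(j+1)$-pattern rooted at $x$ is a subset of $x+\Lambda_{R_{j+1}+L}$ that is the union of a $j$-pattern rooted at $x$ and a $j$-pattern rooted at some $y$ with $|y-x|\ge R_{j+1}$.

Patterns have three properties.

1. Every path from $x$ that reaches distance $R_j$ contains a $j$-pattern rooted at $x$. To see this, stop the path when it first reaches that distance, and apply induction to the stopped path and to its reversal.
2. The number $N_j$ of $j$-patterns with a given root satisfies $N_{j+1}\le(CR2^j)^dN_j^2$. Hence $N_j\le R^{C2^j}$.
3. The two halves of a $(j+1)$-pattern are at distance at least $10R(3/2)^j$. So a $j$-pattern has $2^j$ points, at mutual distance at least $10R$. For any of its points $y_0$, the sum over the others satisfies
$$\sum_{y\ne y_0}|y-y_0|^{2-d}\le\sum_{i\ge0}2^i\big(10R(3/2)^i\big)^{2-d}\le CR^{2-d}.$$

Let $r\ge R_1$, and let $j$ be maximal with $R_j\le r$. Then $2^j\ge cr/\xi^2$. The points of a pattern are thin independently. So the probability that some $j$-pattern rooted at $0$ has at least half its points thin is at most
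$$(2R^C)^{2^j}(Ce^{-c\xi})^{2^{j-1}}\le e^{-c\xi2^j}.$$

Suppose this does not happen and $\operatorname{rad}\mathcal C\ge r$. Then $\mathcal C$ contains a $j$-pattern with at least $2^{j-1}$ points that are not thin. Each such point $y$ is joined to distance $R$ inside $y+\Lambda_{2R}$. Hence $\mathcal C\cap(y+\Lambda_{2R})$ carries a measure $\nu_y$ of mass $\gamma$ with $G\nu_y\le1$.

Given a vertex $w$, let $y_0$ be the point of the pattern nearest to it. For $y\ne y_0$, the support of $\nu_y$ is at distance at least $|y-y_0|/4$ from $w$. By property 3,
$$\sum_yG\nu_y(w)\le1+C\gamma R^{2-d}\le C.$$
Thus $\operatorname{cap}\mathcal C\ge c\xi^52^j$. By Proposition 4, the probability that $\mathcal C$ is finite and has capacity this large is at most $e^{-c\xi2^j}$.

We have shown that $P_p(r\le\operatorname{rad}\mathcal C<\infty)\le2e^{-cr/\xi}$. Since $r/\xi\ge\sqrt r$ in this range, the factor $r^{-2}$ can be inserted by changing the constants. ∎

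## 8. Proof of (c)

Put $g(x)=\langle x\rangle^{2-d}+\xi^{2-d}$.

**Lemma 8.** For $q\in[p_c,p_c+3\varepsilon]$, $D\ni0$ and $n\ge\xi^4$,
$$P_q(x\in\mathcal C_D,\ |\mathcal C_D|\le n)\le C\varepsilon^2n\,g(x).$$

*Proof.* Write the configuration as $\omega\cup\zeta$, as in Proposition 6. Let $Y_0$ be the $\omega$-cluster of $0$. Let $Y_{j+1}$ be the union of the $\omega$-clusters, not used earlier, that are joined to $Y_j$ by a $\zeta$-open edge. The sets $Y_j$ partition $\mathcal C_D$.

Given $Y_0,\dots,Y_j$, the $\zeta$-edges from $Y_j$ to unused vertices and the $\omega$-edges between unused vertices are unexamined. By Harris's inequality, $\tau_-(x-v)\le C\tau_-(x-a)$ for $v\sim a$. So, with $J=C\varepsilon\tau_-$, the bound
$$P(x\in Y_{j+k}\mid Y_0,\dots,Y_j)\le\sum_{a\in Y_j}J^{*k}(x-a)$$
holds for $k=1$, and hence for all $k$ by iteration. By (5), it follows that $\sum_{j<d}P(x\in Y_j)\le C\langle x\rangle^{2-d}$.

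For the later generations, take $k=d$ and use (7):
$$\sum_{j\ge0}P\big(x\in Y_{j+d},\ |Y_0\cup\dots\cup Y_j|\le n\big)\le\|J^{*d}\|_\infty\,E_q[|\mathcal C|\wedge n]\le C\varepsilon n\,\|J^{*d}\|_\infty.$$
Let $\beta=d/(d-1)$. Since $(d-2)\beta<d$, (4) gives $\|J\|_\beta\le C\varepsilon\,\xi^{2-d+d/\beta}=C\xi^{-1}$. Young's inequality then gives $\|J^{*d}\|_\infty\le\|J\|_\beta^d\le C\xi^{-d}$. The lemma follows because $\varepsilon\xi^{-d}=\varepsilon^2\xi^{2-d}$. ∎

**Upper bound in (c).** Put $\rho=|x|/\xi$. If $|x|\ge\xi^2$, then $\rho\ge\sqrt{|x|}$ and the bound follows from (b). Assume now that $|x|<\xi^2$. Set $n_0=\xi^4\max\{1,b\rho\}\le\xi^5$, with $b$ a small constant. We split according to $|\mathcal C|$.

*Small clusters.* By (8) with $q=p$ and $h=2\varepsilon$, together with (4) and Lemma 8,
$$P_p(x\in\mathcal C,\ |\mathcal C|\le n_0)\le Ce^{C\varepsilon^2n_0}e^{-c\rho}g(x)\le Cg(x)e^{-c\rho},$$
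provided that $b$ is small enough.

*Intermediate clusters.* Let $n_0\le n\le\xi^5$. Use Corollary 7 when $\operatorname{cap}\mathcal C\le c_3n$. Otherwise use Proposition 4, bounding its right side by Lemma 8. This gives
$$P_p(x\in\mathcal C,\ n\le|\mathcal C|\le2n)\le Cg(x)e^{-c\varepsilon^2n}.$$
The sum over $n=2^in_0\le\xi^5$ is at most $Cg(x)e^{-c\rho}$.

*Large clusters.* By (a) and $\rho\le\xi$,
$$P_p(\xi^5\le|\mathcal C|<\infty)\le Ce^{-c\xi}\le C\xi^{2-d}e^{-c\rho}.$$

Since $g(x)\le C\langle x\rangle^{2-d}(1+\rho)^{d-2}$, these three estimates give the upper bound.

**Lower bound in (c).** Put $n=K(1+\rho)\xi^4$. For $K$ large, (4) and (6) give
$$P_{p_-}(x\in\mathcal C,\ |\mathcal C|\le n)\ge c\langle x\rangle^{2-d}e^{-C\rho}.$$
At $p_c-3\varepsilon$, the same event has probability at most $C\langle x\rangle^{2-d}$. Applying (8) with $q=p_-$ and $h=2\varepsilon$ completes the proof of the theorem. ∎
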